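\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\se}[1]{{\section{#1}} {\setcounter{equation}{0}}}
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\def\k{{K\"{a}hler }}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\re{\mathop{\rm Re}}
\def\im{\mathop{\rm Im}}
\def\n{\mathfrak{n}}
\def\pf{\noindent{\bf Proof:} }
\def\qed{\hfill\rule{2.1mm}{2.1mm}\medskip}

\begin{document}
\title{{\bf Generalized special Lagrangian fibration for Calabi-Yau threefolds in toric varieties:}\\
{\Large {\bf The singular fibres}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that near the large complex limit, the Calabi-Yau hypersurface attached to any four dimensional reflexive polytope is fibred over $S^3$ by generalized special Lagrangian cycles, singular fibres included. The \k metric is smooth and can be taken in any toric \k class.
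\end{abstract}

\se{Introduction}
Let $M$ and $N$ be dual lattices of rank $4$ and let $\Delta\subset M_\R$ be a reflexive polytope. Let $P$ be a projective toric orbifold whose fan triangulates the boundary of the dual polytope using all of its lattice points $v_1,\dots,v_r$ (\cite{Ba}). The cones of dimension at most $3$ are then unimodular. In the homogeneous coordinates $z_i$, each $m\in\partial\Delta\cap M$ gives an anti-canonical section $s_m=\prod z_i^{\langle m,v_i\rangle+1}$.

Fix numbers $a_m\in\C^*$ and a function $\lambda$ on $\partial\Delta\cap M$ whose lower convex hull triangulates each proper face of $\Delta$ using all of its lattice points. We assume $|\lambda|\le\epsilon_0$, where $\epsilon_0>0$ is a small constant; this can be arranged by scaling $\lambda$. For small $t>0$,
\[
X_t=\Big\{z_1\cdots z_r=\sum_{m\in\partial\Delta\cap M}a_m\,t^{1+\lambda(m)}s_m\Big\}\subset P
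\]
is a smooth Calabi-Yau threefold near the large complex limit. These are the hypersurfaces of \cite{sl3}, with the second parameter used there taken to be a small power of $t$.

Given a \k form $\omega$ and a holomorphic volume form $\Omega$, a {\bf generalized special Lagrangian cycle} is an integral $3$-cycle whose tangent planes satisfy $\omega=0$, $\im\Omega=0$ and $\re\Omega>0$ almost everywhere. It is calibrated by $\re\Omega$ for a metric conformal to the \k metric. We will usually omit the word ``generalized''.

\begin{theorem}\label{main}
Let $\omega_P$ be a toric \k form on $P$. For all small $t$ there are a smooth \k form $\omega_t$ on $X_t$ in the class $[\omega_P]|_{X_t}$, a holomorphic volume form $\Omega_t$, and a continuous surjection $F_t:X_t\to S^3$ with the following properties.
\begin{enumerate}
\item Every fibre is the support of a connected special Lagrangian cycle of multiplicity one for $(\omega_t,\Omega_t)$. These cycles vary continuously.
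\item $F_t$ is a smooth $3$-torus bundle outside a closed set $\tilde\Gamma\subset S^3$. The set $\tilde\Gamma$ is obtained from the trivalent graph $\Gamma$ of section 2 by replacing a neighborhood of each negative vertex with a compact subset of a surface.
\item The fibres over the edges of $\tilde\Gamma$ are products of a nodal $2$-torus and a circle. The fibre over a positive vertex is a $3$-torus with one $2$-torus collapsed to a point.
\end{enumerate}
\end{theorem}

The theorem applies to all 473,800,776 reflexive polytopes of dimension four (\cite{KS}). It gives, for threefolds, the fibration that Ruan set out to construct in \cite{sl1,sl2,sl3} as a form of the Strominger-Yau-Zaslow conjecture \cite{SYZ}. There is one difference. Ruan uses the restriction of $\omega_P$, and we choose the metric within its class. Our metric is not claimed to be Ricci-flat, and the argument does not extend to higher dimension. An example of Yuan \cite{Yu} on $(\C^*)^2$ shows that a global fibration should not be expected for every \k form.

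Ruan \cite{sl3} constructed the smooth fibres outside a neighborhood of an amoeba and left the singular fibres open. For the Ricci-flat metric, the work of Li \cite{Li} and Blum and Liu \cite{BL} gives special Lagrangian tori on a region of almost full volume in any polarized maximal degeneration, again without singular fibres. Global fibrations of the quintic are known in the topological and Lagrangian categories (\cite{Gr1,toric,CM}). The shape of $\tilde\Gamma$ is the one found by Casta\~no-Bernard and Matessi \cite{CM}. Global special Lagrangian fibrations were obtained for Borcea-Voisin threefolds by Gross and Wilson \cite{GW} with a degenerate metric, and for one such threefold by Goldstein \cite{Go1} with a smooth one. Those constructions reduce to complex dimension two.

Near each point of $\Gamma$ the hypersurface carries a local holomorphic action of a circle or a $2$-torus, and we make the metric invariant. Two problems remain.

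The first is that the actions of neighboring vertices do not agree. They are exponentially close, but they must be joined across singular fibres, where the implicit function theorem fails. We write their difference as an infinite product of holomorphic flows, each commuting with a circle that acts without fixed points. One such flow can be absorbed exactly, in a thin slab, by a change of \k potential. The slabs accumulate at one singular fibre and the resulting metric is smooth. The scheme combines a Newton iteration of Moser type with the use of commutators in Anders\'en-Lempert theory \cite{AL}.

The second is the negative vertex, where only a circle acts. The fibres reduce to pseudoholomorphic tori in the symplectic quotients, and the issue is to show that their limits stay disjoint on the fixed locus. Joyce \cite{J1,J2} proved such disjointness for graphs in flat $\C^3$, and predicted the picture at a negative vertex. We make the metric flat along the fixed curve outside one small disc. On the flat part disjointness follows from Euclidean symmetry. In the disc we force all singular points to be Harvey-Lawson cones, and use the similarity principle.

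Section 2 describes $X_t$ and gives a metric that is nearly invariant under all the local actions. Section 3 collects the explicit fibrations and some standard tools. In section 4 we join two torus actions along an edge. Sections 5 and 6 construct the metric and the fibres at a negative vertex. Section 7 proves theorem \ref{main}.\medskip

\noindent{\bf Remark on notations:} We put $R=-\log t^2$. Positive constants $c,C$ do not depend on $t$; the letter $c$ is also used for a level of a moment map. A quantity is {\bf negligible} if it is $O(e^{-cR})$ together with its derivatives up to a fixed high order. We write psh for plurisubharmonic and $\widetilde{\max}$ for the regularized maximum, which equals the maximum when its arguments differ by at least $1$.

\se{The hypersurface near the large complex limit}
Write $y\in N_\R$ as $\sum y_iv_i$, with $y_i\ge0$ supported on a cone of the fan. Let
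\[
B=\{y:\ \min\nolimits_m(\langle m,y\rangle+1+\lambda(m))=0\}.
\]
This is the boundary of a convex polytope. For $y\in B$ let $I=I(y)$ be the set of $i$ for which $y_i$ is largest, and let $A=A(y)$ be the set of $m$ that attain the minimum. Since $\sum y_i=-\min_m\langle m,y\rangle=1+O(\epsilon_0)$, we have $y_i\ge1/5$ for $i\in I$ and $\sum_i(\langle m,v_i\rangle+1)y_i=O(\epsilon_0)$ for $m\in A$. Hence $\langle m,v_i\rangle=-1$ for $m\in A$, $i\in I$. So $A$ is a simplex of the triangulation of a face of dimension at most $4-|I|$.

Let $\Gamma=\{|I|\ge2,\ |A|\ge2\}$ (compare \cite{HZ}). On $\Gamma$ the simplex $A$ is an empty segment or triangle, so it is unimodular. Locally the conditions on $I$ involve only the differences of the $y_i$, $i\in I$, and those on $A$ involve only $y$ modulo these $v_i$. So $\Gamma$ is a trivalent graph.

Let $\hat X_y$ be the model hypersurface obtained by keeping only the terms $m\in A(y)$ in the equation of $X_t$. For $y\in\Gamma$ use the affine chart $\C^I\times(\C^*)^{4-|I|}$. In monomial coordinates, multiplied by suitable constants, $\hat X_y$ is
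\[
\begin{array}{lll}
E: & uv=1-w_1,\quad w_2\in\C^* & \mbox{(edge: $|I|=|A|=2$)},\\
V_+: & u_1u_2u_3=1-w_1 & \mbox{(positive vertex: $|I|=3$, $|A|=2$)},\\
V: & uv=1+w_1+w_2 & \mbox{(negative vertex: $|I|=2$, $|A|=3$)}.
\end{array}
\]
The residue form $\hat\Omega$ is a constant times $d\log u\,d\log w_1\,d\log w_2$, or $d\log u_1\,d\log u_2\,d\log w_1$ on $V_+$. A subtorus $T^2$ of the torus of $P$ preserves $E$ or $V_+$ and $\hat\Omega$. On $V$ there is only the circle $(u,v)\mapsto(e^{i\theta}u,e^{-i\theta}v)$.

We next define a background metric. Fix toric Hermitian norms with $\|z_i\|\le1$, and put
\[
\ell_i=-\log\|z_i\|^2,\qquad \n=\log\sum_m|a_m|^2t^{2\lambda(m)}\|s_m\|^2,\qquad S=R-\n-\sqrt R.
\]
On $X_t$ and on the models, $\sum\ell_i\ge S+\sqrt R-C$. Let $\Theta$ satisfy $\Theta'(s)=2\log(1+e^s)$ and $\Theta(-\infty)=0$. On $W=\{\sum\ell_i>S+1\}\subset P$ define
\begin{equation}\label{q}
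q=\max_{\xi\in\R}\Big\{\sum_i\big(\Theta(\xi-\ell_i)-\xi^2\big)+2S\xi\Big\}.
\end{equation}
The expression is strictly concave in $\xi$. From now on $\xi$ denotes the maximum point, which is given by
\begin{equation}\label{xi}
-\sum_i\log(e^{-\xi}+e^{-\ell_i})=S.
\end{equation}
This gives $\max\ell_i\ge\xi-C$, so the concavity is uniform at $\xi$. Since at most four $\ell_i$ are large at any point, it also gives $R/5\le\xi\le2R$. Define
\[
\rho=R^{-1}\sum_i\min(\ell_i,\xi)\,v_i:\ W\to N_\R.
\]
Up to a bounded error, $-\n$ is the minimum of $\lambda(m)R+\sum(\langle m,v_i\rangle+1)\ell_i$, and no term that involves an $\ell_i\ge\xi$ attains it. So by (\ref{xi}), $\rho$ is within $O(R^{-1/2})$ of $B$. We say that a point lies {\bf over} a subset of $N_\R$ if $\rho$ maps it there. Over a small neighborhood of $y$, the terms $m\notin A(y)$ are smaller than those in $A(y)$ by a factor $e^{-cR}$.

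Derivatives are measured in {\bf unit charts}. At a point of $W$ take an orbifold affine chart in which the $z_i$ are bounded. Use the coordinate $e^{\xi/2}z_i$ if $\ell_i\ge\xi$ and $\log z_i$ otherwise, with $\xi$ evaluated at the point.

If $|I(y)|=2$, we normalize $(u,v,w)$ so that the center $|u|=|v|=|w_j|=1$ has $\ell_u=\ell_v$ and lies over $y$ up to $o(1)$. We then put
\[
d=\log^+|u|+\log^+|v|+\big|\log|w_1|\big|+\big|\log|w_2|\big|.
\]
Near $y\in\Gamma$, $d/R$ is comparable with $|\rho-y|$ up to $o(1)$.

\begin{lm}\label{metric}
For a small constant $\epsilon_1$, the form $\omega^0=\omega_P+\epsilon_1R^{-1}dd^c(q+4R\n)$ is a toric \k form on $W$ with the following properties.
\begin{enumerate}
\item[(a)] In unit charts its potentials have bounded derivatives, and $\omega^0\ge c/R$.
\item[(b)] Let $|I(y)|=2$ and let $\eta$ be small. There is a toric potential $\Phi$ of $\omega^0$ such that for $d\le\eta R$,
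\[
cd^2/R-C\le\Phi\le Cd+C.
\]
As functions of the $\log|w_j|$, $\Phi(0,0,w)$ has Hessian at least $c/R$, and $\Phi(u,v,w)-\Phi(0,0,w)$ has gradient $O(\eta)$.
\end{enumerate}
\end{lm}
\pf The functions $\xi$ and $q$ are smooth in the $e^{-\ell_i}$ and $S$. By (\ref{xi}) and the uniform concavity, the derivatives of $\xi$ and of $q/R$ are bounded in unit charts. Freezing $\xi$ in (\ref{q}) gives
\[
dd^cq\ \ge\ \sum\Theta''(\xi-\ell_i)\,d\ell_i\wedge d^c\ell_i-\sum\Theta'(\xi-\ell_i)\,dd^c\ell_i-2\xi\,dd^c\n .
\]
Here $\pm dd^c\ell_i\le C\omega_P$, $dd^c\n\ge-C\omega_P$ and $2\xi\le4R$. Hence
\[
\omega^0\ge\tfrac12\omega_P+\epsilon_1R^{-1}\sum\Theta''(\xi-\ell_i)\,d\ell_i\wedge d^c\ell_i .
\]
Since $\Theta''(s)$ is comparable with $\min(1,e^s)$, this proves (a).

The Hessian bound in (b) is (a) on $u=v=0$. Subtract from $\Phi$ the tangent affine function of $\Phi(0,0,w)$ at the center. The upper bound for $\Phi$ follows from (a). For the lower bound, insert in (\ref{q}) the maximum point $\xi_0$ belonging to $(0,0,w)$. We get
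\[
\Phi(u,v,w)-\Phi(0,0,w)\ge\epsilon_1R^{-1}\big(\Theta(\xi_0-\ell_u)+\Theta(\xi_0-\ell_v)\big)-o(1).
\]
Now $\Theta(s)\ge\max(s,0)^2$ and $\xi_0-\ell_u=\log|u|^2+O(\sqrt R+\sum|\log|w_j||)$, and likewise for $v$. With the Hessian bound this gives the estimate. Finally $dq=-\sum\Theta'(\xi-\ell_i)d\ell_i+2\xi\,dS$. Setting $u=v=0$ changes these coefficients by $O(\eta R)$, and changes the $\log|w_j|$-derivatives of the $\ell_i$, of $\n$ and of the potential of $\omega_P$ negligibly.
\qed

Near $y\notin\Gamma$, $X_t$ is a graph over a domain in a three dimensional algebraic torus, and $(\omega^0,\Omega_t)$ is close to an invariant pair on that torus. There are two cases.
\begin{itemize}
\item If $I=\{i\}$, the torus is the open orbit of $z_i=0$. By (\ref{xi}), $\ell_i\ge\xi+\sqrt R-C$ on $X_t$. So the error is $O(e^{-c\sqrt R})$, while the invariant metric lies between $c/R$ and $C$ in logarithmic coordinates.
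\item If $|A|=1$, the torus is the coset $\hat X_y$. The error is negligible. Here all $\ell_i\le\xi+\sqrt R+C$, so the invariant metric lies between $e^{-C\sqrt R}$ and $C$.
\end{itemize}
We call the compact orbits {\bf flat tori}. They are all homologous in $X_t$, as $B\setminus\Gamma$ is connected. We normalize $\Omega_t$ and all the model forms to have period $1$ on them.

\begin{lm}\label{chart}
Let $K$ be a vertex of $\Gamma$ or a compact segment inside an edge, with model $\hat X$. Over a sufficiently small neighborhood of $K$ there is a holomorphic embedding $\iota$ of $X_t$ in $\hat X$, negligibly close to the inclusion in $P$, with $\iota^*\hat\Omega=\Omega_t$.
\end{lm}
\pf Over the $\eta$-neighborhood, the omitted terms are $O(e^{-c_0R})$ with $c_0$ independent of small $\eta$. Each step below shrinks the domain slightly and loses at most a factor $e^{C\eta R}$.

Solving the equation for $w_1$ identifies $X_t$ with a domain in $\hat X$, and $\Omega_t-\hat\Omega$ is negligible. Let $\Omega'$ be the average of $\Omega_t$ under $T^2$, or under the circle for $V$. Cartan's formula, integrated along the orbits, gives a negligible holomorphic primitive of $\Omega_t-\Omega'$. By Moser's argument we may assume $\Omega_t=\Omega'=\varphi\hat\Omega$. Here $\varphi$ is a Laurent series with constant term $1$, in $w_1$ for $E$ and $V_+$, and in $(w_1,w_2)$ for $V$.

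For $E$ and $V_+$ solve $d\log w_1'=\varphi\,d\log w_1$ with $w_1'=1$ at $w_1=1$. Multiply $v$ (or $u_3$) by $(1-w_1')/(1-w_1)$.

For $V$ put $p=1+w_1+w_2$. Termwise integration gives a primitive $\beta$ of $(\varphi-1)d\log w_1\wedge d\log w_2$. The part of $\{p=0\}$ that concerns us is a plane domain bounded by three circles. Subtract multiples of the $d\log w_j$ from $\beta$ to make it exact there. By Cauchy's formula its integral has the form $g_1(w_1)+g_2(w_2)$, with $g_j$ holomorphic on an annulus. Subtract $dg_1+dg_2$ as well. Now $\beta$ restricts to zero on $\{p=0\}$, so the Moser map $g$ preserves this curve. Lift $g$ to $V$ by multiplying $v$ by $(p\circ g)/p$.
\qed

\se{Explicit fibres and their perturbation}
By a {\bf fibration} of a set we mean a family of special Lagrangian cycles with disjoint supports that covers the set, such that the cycle through a point depends continuously on the point.

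We use the following facts about calibrated cycles (\cite{HL,Si}). Cycles of bounded mass in a compact set, for uniformly convergent metrics, have a subsequence that converges to a calibrated cycle. The mass measures converge, and the supports converge in Hausdorff distance. For smooth metrics tangent cones exist, and convergence is smooth near a regular point of multiplicity one of the limit. By Almgren's theorem \cite{Alm} the singular set has dimension at most $1$. Hence each component of the regular part is itself a calibrated cycle.

On $E$ or $V_+$ put $h=\log w_1$. Take a $T^2$-invariant \k form on an open set, with moment map $(\mu_1,\mu_2)$. The contraction of $\hat\Omega$ with the two generators is an imaginary multiple of $dh$. So the compact level sets of
\[
(\mu_1,\mu_2,\re h)
\]
form a fibration (\cite{HL,Go2,Gr2}). We call them {\bf explicit fibres}. Each contains one orbit over each point of a circle $\re h={\rm const}$. They are smooth tori unless they contain a degenerate orbit, and in that case they are as in theorem \ref{main} (3).

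Note also that a moment map for an action preserving $\omega$ and $\Omega$ satisfies $d(|\Omega|*d\mu)=0$ on a special Lagrangian. So a closed smooth special Lagrangian in the domain of such an action is invariant.

The next lemma is McLean's theorem \cite{ML} with the constants tracked, as in \cite{sl1}.

\begin{lm}\label{ift}
There is a number $n_0$ with the following property. Let $\Lambda\ge2$, and let $(\omega,\Omega)$ be given on $T^3\times\{|y|<\Lambda^{-1}\}$, with all the tori $T^3\times\{y\}$ special Lagrangian. Assume that the $C^6$-norms of $\omega$, $\Omega$ and their inverses are at most $\Lambda$. Let $(\omega',\Omega')$ be a second pair at $C^4$-distance $\epsilon\le\Lambda^{-3n_0}$, with $\omega'$ and $\im\Omega'$ exact. Then through each point of $T^3\times\{0\}$ there passes a graph $y=\sigma(x)$ that is special Lagrangian for $(\omega',\Omega')$, with $\|\sigma\|_{C^2}\le\Lambda^{n_0}\epsilon$. It is the only one with $\|\sigma\|_{C^2}\le\Lambda^{-n_0}$, and its deformations foliate a neighborhood of it.
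\end{lm}
\pf Send $\sigma\in C^{1,\alpha}$ to the restrictions of $\omega'$ and $\im\Omega'$ to its graph, which are exact forms of class $C^\alpha$, together with its value at the given point $x_0$. Identify normal fields with $1$-forms $\theta$. For the unperturbed pair the linearization is
\[
\theta\mapsto\big(d\theta,\ d(|\Omega|*\theta),\ \theta(x_0)\big).
\]
The first two components are onto and have a three dimensional kernel, which must consist of the constant $\sigma$. So the linearization is invertible. Energy and Schauder estimates on the standard torus bound its inverse by a power of $\Lambda$. The second derivative of the map is also bounded by a power of $\Lambda$, and the same holds with one more derivative in the norms. The contraction principle gives the lemma. The linearization stays invertible at the solution for every $x_0$, which gives the last statement.
\qed

By the uniqueness, two tori given by this lemma coincide if they meet. We will also use the usual logarithmic cutoff.

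\begin{lm}\label{cut}
Let $\Phi_0$ and $\Phi_1$ be strictly psh near a compact submanifold, let $r$ be the distance to it, and assume $\Phi_1-\Phi_0=O(r^2)$. Let $\chi$ increase from $0$ to $1$ on $[1,2]$. Then for small $s$,
\[
\Phi_0+\chi(\log r/\log s)\,(\Phi_1-\Phi_0)
\]
is strictly psh. Its $dd^c$ is $(1-\chi)dd^c\Phi_0+\chi\,dd^c\Phi_1+O(1/|\log s|)$.
\end{lm}
\pf The $j$-th derivatives of the cutoff are $O(r^{-j}/|\log s|)$.
\qed

\se{Joining two torus actions along an edge}
In this section $w=w_2$, so that $E=\{(u,v,w):uv\ne1,\ w\ne0\}$ and $h=\log(1-uv)$. The torus $T^2$ acts on $u,v,w$ with weights $(1,0)$, $(-1,0)$, $(0,1)$. Put
\[
x=\log|w|,\qquad c=|u|^2-|v|^2,\qquad\Phi_0=|u|^2+|v|^2+x^2.
\]
The explicit fibres of $dd^c\Phi_0$ are the level sets of $(c,x,\re h)$. We call them standard. The singular ones have $c=\re h=0$. Fix $0<\delta<1$, and let
\[
D_a=\{|u|,|v|<10a,\ |x|<a,\ |\re h|<a\delta\},\qquad Q=\{|c|,|x|\le1,\ |\re h|\le\delta\}.
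\]
A {\bf lifted map} $G=(g,f)$ consists of a holomorphic map $g$ that preserves $\hat\Omega$ and a holomorphic function $f$. It acts on $E\times\C$ by $(z,s)\mapsto(g(z),s+f(z))$, and on potentials by $G^*\Phi=\Phi\circ g+\re f$. A {\bf lifted field} is a divergence free holomorphic vector field together with a holomorphic function. We let $T^2$ act trivially on the factor $\C$.

\begin{prop}\label{join}
Let $G$ be a lifted map on $D_4$ within $\epsilon$ of the identity, with $\epsilon$ small. Then there is a smooth function $\Phi$ on $D_2$ with $\|\Phi-\Phi_0\|_{C^{10}}\le\epsilon^{1/5}$ and
\[
\Phi=\Phi_0\ \mbox{ for }x\le-\tfrac12,\qquad\Phi=G^*\Phi_0\ \mbox{ for }x\ge\tfrac12,
\]
such that $Q$ has a fibration for $(dd^c\Phi,\hat\Omega)$. The singular fibres form an arc and are products of a nodal torus and a circle. At a fixed distance from them, the fibres are $O(\epsilon^{1/6})$-close in $C^2$ to standard fibres.
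\end{prop}

The proof rests on a factorization. Put $\Lambda_0=\log(1/\epsilon)-C$ and $\Lambda_j=(4/3)^j\Lambda_0$.

\begin{lm}\label{factor}
There are lifted fields $\xi_1,\xi_2,\dots$ on $D_3$, grouped in consecutive blocks $j=0,1,\dots$, with the following properties. Block $j$ has at most $\Lambda_j^{11}$ members. Each has norm at most $e^{-\Lambda_j/3}$ and a single weight $(m,l)$, where
\[
m\ne0,\qquad|l|\le\Lambda_j^5.
\]
The products $G_n=\exp\xi_n\circ\cdots\circ\exp\xi_1$ converge to a map $G_\infty$, and $G_\infty\circ G^{-1}$ commutes with $T^2$.
\end{lm}
\pf We first show that a lifted field of weight $(0,l)$, $l\ne0$, is a sum of four brackets $[\alpha,\beta]$. Here $\alpha$ is one of the divergence free fields
\[
uw\partial_w,\qquad vw\partial_w,\qquad(1-uv)\partial_v,
\]
of weights $(\pm1,0)$, and $\beta$ has weight $(\mp1,l)$. For the vector field part $\xi$ we have $\imath(\xi)\hat\Omega=d\theta$, with
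\[
\theta=l^{-1}\imath(w\partial_w)\imath(\xi)\hat\Omega=w^l\big(a(uv)\,u\,dv+b(uv)\,v\,du\big).
\]
If $\imath(\beta)\hat\Omega=d\theta'$, then $\imath([\alpha,\beta])\hat\Omega=d({\cal L}_\alpha\theta')$. Taking $\alpha=uw\partial_w$ and $\theta'=l^{-1}w^la\,dv$ gives the first term of $\theta$, and the second is symmetric. The function part can be written, with a constant $f_0$, as
\[
w^l\big(f_0(1-uv)+uvf_1(uv)\big)=(1-uv)\partial_v(f_0w^lv)+uw\partial_w(l^{-1}w^lvf_1).
\]
This proves the claim.

Let $Y_1,Y_2$ be the generators of $T^2$. Consider the action $G^{-1}T^2G$, pushed forward by the blocks before $j$. Assume that its generators are $Y_i+e_i$, with $|e_i|\le\epsilon_j=e^{-\Lambda_j}$ on $D_{3+2^{-j-1}}$. This holds for $j=0$. In what follows we pass to $D_{3+2^{-j-2}}$. As $2^j\le\Lambda_j^3$, Cauchy estimates cost only powers of $\Lambda_j$, and we omit these from the $O$-terms.

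Let $e_{i,k}$ be the component of $e_i$ of weight $k=(k_1,k_2)$. The two generators commute and have period $2\pi$. To first order these facts say
\[
k_1e_{2,k}-k_2e_{1,k}=O(\epsilon_j^2),\qquad e_{i,0}=O(\epsilon_j^2).
\]
The components with $|k|>\Lambda_j^5$ sum to $O(\exp(-c2^{-j}\Lambda_j^5))$, which is smaller still. Put
\[
\xi=\pm\sum_{0<|k|\le\Lambda_j^5}\frac{k_1e_{1,k}+k_2e_{2,k}}{i|k|^2}.
\]
With the right sign, pushing forward by any lifted map of the form ${\rm id}+\xi+O(\epsilon_j^{3/2})$ reduces the $e_i$ to $O(\epsilon_j^{3/2})\le\epsilon_{j+1}$.

We take for this map a product of flows. A summand of $\xi$ with $k_1\ne0$ contributes its own time one flow. A summand with $k_1=0$ is a sum of brackets $[\alpha,\beta]$. Each bracket contributes the group commutator of the flows of $\epsilon_j^{1/2}\alpha$ and $\epsilon_j^{-1/2}\beta$, which is ${\rm id}+[\alpha,\beta]+O(\epsilon_j^{3/2})$. There are $C\Lambda_j^{10}$ factors, each of size $O(\epsilon_j^{1/2})$. They form block $j$. The products converge, and the limit conjugates $G^{-1}T^2G$ to $T^2$.
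\qed

\noindent{\bf Proof of proposition \ref{join}:} Choose consecutive intervals $J_1,J_2,\dots$ on the $x$-axis, starting at $-1/4$, with $|J_n|=\Lambda_j^{-12}$ for $n$ in block $j$. They accumulate at some $x_\infty<0$. Let $\chi_n$ increase from $0$ to $1$ in the middle third of $J_n$.

We first absorb a single field $\xi_n$, of weight $(m,l)$. It commutes with the flow $\phi_s$ of
\[
w\partial_w-\frac lm(u\partial_u-v\partial_v).
\]
The imaginary flow is a circle in $T^2$ without fixed points, and its moment map is $\nu=x-(l/m)c$. For a constant $a$ put
\[
\Phi^a=\min_s\,(\Phi_0\circ\phi_s-2as).
\]
Then $dd^c\Phi^a$ is the pullback of the reduced \k form at the level $\nu=a$, and $\Phi_0=\max_a\Phi^a$. The maximum is attained at $a=\nu$, with second derivative at most $-\Lambda_j^{-C}$. Define
\[
\Psi_n=\max_a\ \big(\exp\chi_n(a)\xi_n\big)^*\Phi^a,
\]
the maximum being taken near $a=\nu$. Since $\xi_n$ is exponentially small in $\Lambda_j$, the function $\Psi_n$ is smooth and invariant under the circle. Each derivative of $\Psi_n-\Phi_0$ is bounded by a power of $\Lambda_j$ times $e^{-\Lambda_j/3}$.

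By Legendre duality, the reduced \k form of $\Psi_n$ at level $a$ is the pullback of that of $\Phi_0$ by $\exp\chi_n(a)\xi_n$. This map also preserves the reduced holomorphic $2$-form. An invariant cycle in a level set is special Lagrangian exactly when its reduction is. So we obtain a fibration for $\Psi_n$ as follows: apply $\exp(-\chi_n(a)\xi_n)$ to each standard fibre with $\nu=a$, and move the result along $\phi_s$ into the new level set. These fibres, including the singular ones, are the images of the standard fibres under one diffeomorphism close to the identity.

In the tube $\{|c|,|\re h|<\Lambda_j^{-18}\}$ we have $|\nu-x|\le\Lambda_j^{-13}$. So there $\Psi_n=\Phi_0$ near the left end of $J_n$, and $\Psi_n=(\exp\xi_n)^*\Phi_0$ near the right end. Let $\vartheta_n$ be a cutoff function of $(c,\re h)$, supported in the tube and equal to $1$ on the tube of half the size. Put
\[
\varphi_n=\vartheta_n(\Psi_n-\Phi_0)+(1-\vartheta_n)\chi_n(x)\big((\exp\xi_n)^*\Phi_0-\Phi_0\big),
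\]
\[
\Phi=\Phi_0+\sum_n\varphi_n\circ g_{n-1},
\]
where $g_n$ is the map of $E$ underlying $G_n$. The series converges in $C^\infty$ and satisfies the stated bound. The maps $g_{n'}$ with $n'\ge n-1$ differ from each other by much less than $|J_n|$. So the sum telescopes:
\[
\Phi=G_{n-1}^*(\Phi_0+\varphi_n)\ \mbox{ on the slab }x\circ g_{n-1}\in J_n,\qquad
\Phi=G_\infty^*\Phi_0\ \mbox{ for }x\circ g_\infty\ge x_\infty.
\]

In the $n$-th slab we take the fibres just constructed in the inner part of the tube. Outside the tube of a quarter of the size, the standard fibres are smooth. Their preimages under $g_{n-1}$ satisfy lemma \ref{ift} with $\Lambda=\Lambda_j^C$, and the perturbation is at most $e^{-\Lambda_j/5}$. The lemma supplies the remaining fibres. By its uniqueness statement the two kinds agree where both are defined. Near the common boundary of slabs $n$ and $n+1$, all fibres are preimages of standard fibres under $g_n$. As $n\to\infty$ the fibres converge to those of $G_\infty^*\Phi_0$, smoothly away from the singular fibre. Thus we have a fibration of all the slabs and of the region beyond them.

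Finally, $G_\infty^*\Phi_0-G^*\Phi_0$ is invariant under $g^{-1}T^2g$, and so are the two \k forms. We interpolate between them in $0<x<1/2$ with an invariant cutoff, and use the explicit fibres of this action.
\qed

\se{A metric for the negative vertex}
Let $Y=(\C^*)^2$, $\Omega_Y=d\log w_1\wedge d\log w_2$, $p=1+w_1+w_2$ and $H=\{p=0\}$. Then $V=\{uv=p\}$ projects to $Y$. The fixed curve $Z=\{u=v=0\}$ is identified with $H$. An invariant cycle in a level set of the moment map $\mu$ is special Lagrangian when the reduced \k form and $\im\Omega_Y$ vanish on its image in $Y$. We always normalize $\mu|_Z=0$.

We need coordinates along $H$ whose rotations extend to circle actions on the three ends of the pair of pants. The ones we use are singular at one point. Fix non-real $a_1,a_2$ with
\[
1+a_1+a_2=0,\qquad|a_1|<|a_2|<1.
\]
Let $z_+=(a_1,a_2)\in H$ and let $z_-$ be its conjugate. Put
\[
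\zeta=\frac{w_1(w_2-a_2)}{a_2w_1-a_1w_2},\qquad\zeta+1=\frac{w_2(w_1-a_1)}{a_2w_1-a_1w_2},
\]
\[
\tilde p=\frac1{\zeta+1}\log\frac{w_1}\zeta-\frac1\zeta\log\frac{-w_2}{\zeta+1}.
\]
On $H\setminus\{z_+\}$ we have $\zeta=w_1$, and we take the logarithms to vanish there. With $\sigma=a_1/w_1-a_2/w_2$ one has $a_1/w_1=1+(\zeta+1)\sigma$ and $a_2/w_2=1+\zeta\sigma$. Therefore
\[
\Omega_Y=\Big(\frac1{1+\zeta\sigma}-\frac1{1+(\zeta+1)\sigma}\Big)d\sigma\wedge d\zeta=d\tilde p\wedge d\zeta .
\]
So $(\tilde p,\zeta)$ are coordinates near $H\setminus\{z_+\}$. Define
\[
(\zeta_1,h_1)=(\zeta,-\zeta\tilde p),\quad(\zeta_2,h_2)=(\zeta+1,(\zeta+1)\tilde p),\quad(\zeta_3,h_3)=\big(\tfrac1{\zeta+1},(\zeta+1)\tilde p\big).
\]
Let $C_1=\{w_1=0,|w_2|=1\}$ and $C_2=\{w_2=0,|w_1|=1\}$, and let $C_3$ be the circle $|w_1|=|w_2|$ at infinity. The inequalities on the $a_j$ say that $w_1/\zeta$ has winding number zero on $C_1$, and that $w_2/(\zeta+1)$ has winding number zero on $C_2$ and $C_3$. It follows that $(e^{h_k},\zeta_k)$ extend to holomorphic coordinates near $C_k$. Up to a factor $1+O(\zeta_k)$, the functions $e^{h_k}$ are $-w_2$, $-w_1$ and $-w_1/w_2$. Also $\Omega_Y=\pm dh_k\wedge d\log\zeta_k$.

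We call $\{|\re h_k|<\delta_0,\ 0<|\zeta_k|<\delta_0\}$ the $k$-th {\bf end}, and allow $\delta_0$ to decrease. Rotation of $\zeta_k$ preserves $\Omega_Y$ and $H$. It lifts to $V$, preserving $u/v$. With the given circle it generates an action of $T^2$ over the end, isomorphic to the one on $E$. Put $\psi_H=|\zeta|^2+|\zeta+1|^2$. Its $dd^c$ is invariant on each end.

\begin{prop}\label{model}
There are a holomorphic function $f$, defined near $H\setminus\{z_+\}$ and on the ends, and a strictly psh function
\[
\Phi_V=\psi(w)+\tau\log\big(1+e^{\gamma(w)}(|u|^2+|v|^2)\big)
\]
on $V$, with the following properties.
\begin{enumerate}
\item[(a)] Let $\Phi_{\rm flat}=\psi_H+\re f+\tau|\tilde p/p|\,(|u|^2+|v|^2)$. Along $Z\setminus\{z_+\}$, the function $\Phi_V-\Phi_{\rm flat}$ vanishes together with its differential and its $dd^c$.
\item[(b)] $\Phi_V-\psi_H-\re f$ is $T^2$-invariant over each end. For some $\delta_1<\delta_0$, the circle $Z\cap\{|\zeta_k|=\delta_1\}$ lies on a compact explicit fibre over the end.
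\item[(c)] There is an invariant special Lagrangian cycle $L_*\subset\{\mu=0\}$, homologous to the flat tori, with $L_*\cap Z=\{z_+,z_-\}$. Its tangent cones there are Harvey-Lawson cones. Near each of $z_\pm$ there are coordinates $(p',\zeta')$ with $\Omega_Y=dp'\wedge d\zeta'$ and $H=\{p'=0\}$, in which the reduced metric at level $0$ is invariant under translations of $\zeta'$, and the image of $L_*$ is a graph over the $p'$-plane.
\end{enumerate}
\end{prop}
\pf We start from $\psi=|w_1|^2+|w_2|^2$ and $\gamma=-\log|w_1w_2|$. On $H$ these satisfy $\psi=\psi_H$ and $e^\gamma=|\tilde p/p|$. We never change them on $H$, and $f$ will vanish on $H$. This gives (a), because a smooth function on $Y$ that vanishes on $H$ pulls back to $\re(uv\,a(\zeta))+O(|uv|^2)$.

{\it The ends.} Along $C_1$ the definition of $h_1$ gives
\[
\psi-\psi_H=e^{2\re h_1}-1+2\re\big(\zeta_1\log(w_1/\zeta_1)\big)+O(r^2),
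\]
where $r$ is the distance to $C_1$. Along $C_2$ the corresponding term is $-2\re(\zeta_2\log(-w_2/\zeta_2))$. On $C_k$ the arguments of these logarithms run over circles that do not surround $0$. So we can approximate the logarithms by polynomials $\Pi_k$ with $\Pi_k(1)=0$. Let $e_k(\zeta)$ be rational with its only pole at $a_1$, equal to $1$ at $\zeta_k=0$, and vanishing to second order at the other two punctures. Put
\[
f=2\zeta_1e_1\,\Pi_1(w_1/\zeta_1)-2\zeta_2e_2\,\Pi_2(-w_2/\zeta_2).
\]
On each end let $\psi_k$ be $\psi_H+\re f$ plus the average of $\psi-\psi_H-\re f$ under the rotation. Then $dd^c\psi_k$ is the average of $dd^c\psi$, so it is positive, and $\psi_k=\psi$ on $H$.

For $k=1,2$, the difference $\psi-\psi_k$ is $O(r^2)$ plus the approximation error, which vanishes on $H$ and is as small as we wish. Remove the error with a fixed cutoff. Then use lemma \ref{cut} along $C_k\subset\C^2$ to make $\psi=\psi_k$ near $C_k$. For $k=3$, the difference is $O(|w|)$ in logarithmic coordinates while the metric has size $|w|^2$, so an ordinary cutoff far out is enough. We also replace $\gamma+\log|p|$ by its average on the ends, by a cutoff. Then $dd^c\gamma\ge-C\,dd^c\psi$ on $Y$, and this implies that $\Phi_V$ is strictly psh for small $\tau$.

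For $dd^c\psi$, the level sets of $\re h_k$ and the moment map of the rotation are compact near $C_k$. This persists for small $\tau$, and gives (b).

{\it The cycle.} The torus $T=\{|w_j|=|a_j|\}$ is special Lagrangian for $dd^c\psi$. It misses the ends, and meets $H$ transversally at $z_\pm$. Let $z$ be one of these points. Take the axis $\zeta'=0$ to be the conjugate of the line $T_zH$ with respect to the totally real plane $T_zT$. We obtain coordinates $(p',\zeta')$ centered at $z$, with $\Omega_Y=dp'\wedge d\zeta'$, $\zeta'=w_1-w_1(z)$ on $H=\{p'=0\}$, and
\[
T_zT=\{\zeta'=ik\bar p'\},\qquad k\in\R^*.
\]
Up to a pluriharmonic function, $\psi$ differs from $2|\zeta'|^2+2k^2|p'|^2$ by a function that vanishes on $H$ and is a Hermitian form plus $O(r^3)$. Here $r$ is the distance to $z$. Use lemma \ref{cut} to remove this difference near $z$. In a still smaller ball replace $T$ by its tangent plane, by cutting off a generating function for the symplectic form $\im\Omega_Y$. Call the new torus $\Sigma_0$.

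The plane $T_zT$ is Lagrangian for both Hermitian forms, so $d^c$ of each vanishes on it. Hence $dd^c\psi|_{\Sigma_0}=d\alpha$, where $\alpha$ is supported in an annulus around $z$ and $|\nabla^j\alpha|=o(1)r^{1-j}$ as the parameter $s$ of lemma \ref{cut} tends to $0$. Add to $\psi$ a function that vanishes on $\Sigma_0$, whose normal derivative is prescribed by $d^c|_{\Sigma_0}=-\alpha$, and whose support lies in a thin cone around the annulus. It misses $H$ and is $o(1)$ in $C^2$. Now $\Sigma_0$ is special Lagrangian.

Change $\gamma$ near $z$, but not on $H$, so that $e^\gamma|p|=|p'|$. Near $z$, the reduced potential of $\Phi_V$ at level $0$ is then
\[
2|\zeta'|^2+2k^2|p'|^2+\tau\log(1+2|p'|)
\]
up to a pluriharmonic function. It is invariant under $(p',\zeta')\mapsto(e^{i\theta}p',e^{-i\theta}\zeta')$. Setting the moment map of this rotation and $\re(p'\zeta')$ to zero gives the special Lagrangian disc
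\[
\zeta'=i\,{\rm sign}(k)\,\frac{\bar p'}{|p'|}\Big(k^2|p'|^2+\frac{\tau|p'|}{2+4|p'|}\Big)^{1/2}.
\]
Its lift to $V$ has a Harvey-Lawson cone at $z$ (see lemma \ref{cone}). On a fixed annulus it is $O(\tau)$-close to $\Sigma_0$. The two have the same $\im\Omega_Y$-flux, since both are discs. So we can join them by a generating function, at both $z_+$ and $z_-$. On the resulting torus the reduced \k form is $O(\tau)$, is supported away from $z_\pm$, and has integral zero. It therefore has an $O(\tau)$ primitive supported away from $z_\pm$. We remove it as before, by an $O(\tau)$ change of $\psi$ away from $H$ and the ends. The lift of the torus is $L_*$.
\qed

\se{The singular fibres at a negative vertex}
Let $U\subset V$ be an invariant domain that meets each orbit of the complexified circle in a connected set. Let $K\subset U$ be a compact invariant domain, and let $\omega$ be an invariant \k form on $U$. Put $Z_0=Z\setminus\bigcup_k\{|\zeta_k|<\delta_1\}$. We call a smooth invariant special Lagrangian torus in $U$ {\bf admissible} if it lies in a level $\mu\ne0$ and its image in $Y$ is an embedded torus whose inclusion is a homotopy equivalence. We assume the following.
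\begin{enumerate}
\item[(H1)] $Z_0\cup L_*$ lies in the interior of $K$, and near it $\omega$ is a constant multiple of $dd^c\Phi_V$.
\item[(H2)] A neighborhood of $\partial K$ has a fibration by invariant cycles that lie in a compact subset of $U\setminus Z_0$ and are admissible when $\mu\ne0$. We call them boundary fibres.
\item[(H3)] Each point of $Z\cap K$ outside the interior of $Z_0$ has a neighborhood covered by explicit fibres over an end, along which $\omega$ is $T^2$-invariant.
\end{enumerate}

\begin{prop}\label{neg}
After adding to $\omega$ the $dd^c$ of a smooth invariant function supported near $Z_0$, the boundary fibres extend to a fibration of $K$. The fibres are connected and have multiplicity one. Where $\mu\ne0$ they form a smooth torus bundle.
\end{prop}

Lemmas \ref{smooth}, \ref{line} and \ref{cone} do not use (H1), so they will also apply after the metric is changed.

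The quotient at level $c$ is a domain in $Y$ with a \k form $\omega_c$, which is smooth except on $H$ when $c=0$. The forms $\omega_c$ and $\im\Omega_Y$ span a positive $2$-plane orthogonal to $\re\Omega_Y$. So there is an almost complex structure $J_c$, compatible with $\re\Omega_Y$, whose complex lines are the planes on which both vanish. Its first Chern class is zero. Invariant special Lagrangians reduce to $J_c$-holomorphic curves. For these we use Gromov compactness, positivity of intersections and the adjunction formula \cite{MS}. An integral cycle with $J$-complex tangent planes is a $J$-holomorphic curve \cite{RT}. Note that any two $2$-cycles in $Y$ have intersection number zero.

\begin{lm}\label{smooth}
The admissible tori form a smooth fibration of $K\cap\{\mu\ne0\}$. One that meets $K$ is either a boundary fibre or contained in $K$.
\end{lm}
\pf By positivity of intersections, distinct admissible tori are disjoint. This gives the second statement.

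An admissible torus has a three dimensional family of deformations \cite{ML}, all invariant. Those with fixed $c$ are solutions of a Cauchy-Riemann equation in the normal bundle of the reduced torus. This bundle has degree zero, so nonzero solutions have no zeros. Hence the family foliates a neighborhood, and the union of the admissible tori is open.

It is also closed in $K\cap\{\mu\ne0\}$. Indeed the reduced tori have fixed area. They cannot bubble or pinch, since $\pi_2(Y)=0$ and they are $\pi_1$-injective. A limit is simple because its class is primitive, and it is embedded by adjunction. Finally each component of $K\cap\{\mu\ne0\}$ reaches $\partial K$ along the gradient flow of $\mu$.
\qed

A {\bf limit fibre} is a limit of admissible tori that meet $K$, with $c\to0$. The limit fibres cover $K\cap\{\mu=0\}$. We have to prove that they are disjoint.

The complement in $V$ of $\{u=0\}\cong\C\times H$ is $(\C^*)^3$, and the tube map $H_1(H)\to H_2((\C^*)^3)$ is injective. So $H_3(V,\Z)$ is generated by the flat torus. A limit fibre therefore has the least positive mass possible for a calibrated cycle. Its regular part is thus connected and has multiplicity one. Applying the same remark to $L+L'$, we see that two such cycles that share an open piece are equal.

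\begin{lm}\label{line}
Every limit fibre $L$ is the limit of admissible tori $L(c)$ as $c\to0$ through all small values of one sign.
\end{lm}
\pf This is clear for a boundary fibre, so let $L$ lie in the interior of $K$. Let it be the limit of tori $L_j$ at levels $c_j$, say positive. Deform $L_j$ in the direction of the class $[d\arg u]$, with the level $c$ as parameter. The velocity is a closed form $\theta$, cohomologous to a constant multiple of $d\arg u$, and $d(|\Omega|*\theta)=0$.

The form $\im\hat\Omega$ is exact on $V$. It has a primitive $\beta$ that vanishes at the points of $Z$, by the relative Poincar\'e lemma and $H^2(Z)=0$. On $K\cap\{\mu>0\}$ the distance to $Z$ is $O(|u|)$, so $\beta\wedge d\arg u$ is bounded. By Stokes' formula,
\[
\frac d{dc}\int\beta\wedge d\arg u={\rm const}\int|\Omega|*\theta\wedge d\arg u={\rm const}\int|\Omega|\,|\theta|^2,
\]
where the integrals are over the moving torus. So $\int\|\theta\|_{L^2}^2\,dc$ is bounded. By the Cauchy-Schwarz inequality, the deformation sweeps out volume at most $C\sqrt{c_j}$. For large $j$ it therefore stays near $L$, and by the compactness in lemma \ref{smooth} it exists for all $0<c\le c_j$. Use it for $c_{j+1}<c\le c_j$.
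\qed

A tangent cone at a point of $Z$ is an invariant special Lagrangian cone in $\{|u|=|v|\}\subset\C^3$. After a linear change of coordinates, the reduced data are $dp\wedge d\zeta$ and the potential $|\zeta|^2+2|p|$. Let
\[
\Pi_\alpha=\{p\in e^{i\alpha}\R,\ \zeta\in e^{-i\alpha}\R\}.
\]
The line $p=0$ cuts $\Pi_\alpha$ into two half planes, each the reduction of a $3$-plane. The invariant cones are known (\cite{Ha,J3}). We derive what we need.

\begin{lm}\label{cone}
\begin{enumerate}
\item[(a)] Away from $p=0$, the reduction of such a cone is a finite sum of disjoint pieces. Each is a half plane or a surface on which $p$ is a covering of $\C^*$.
\item[(b)] A cone of density less than $2$ has multiplicity one. It is a plane, or one of the two Harvey-Lawson cones $\zeta=\pm i\bar p/|p|^{1/2}$, of density $\pi/\sqrt3<1.9$.
\item[(c)] If a tangent cone of a limit fibre reduces to half planes only, then it reduces to a sum of planes $\Pi_\alpha$. In particular it is not a single $3$-plane.
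\end{enumerate}
\end{lm}
\pf Contract the two equations with the Euler field. This shows that on the sphere $|\zeta|^2+2|p|=1$ the link consists of orbits of
\[
\dot\zeta=-2\bar p,\qquad\dot p=2|p|\bar\zeta .
\]
The quantity $a=\im(p\zeta)$ is constant. With $y=|\zeta|^2$,
\[
\dot y^2=4y(1-y)^2-16a^2,\qquad(\arg\zeta)^\cdot=\frac{2a}y,\qquad(\arg p)^\cdot=-\frac{4a}{1-y}.
\]
An orbit contributes $\frac12\int(1-y)\,dt$ to the density. If $a=0$ we get a half plane, of density $1$. If $a\ne0$, the orbit is closed because the mass is finite. This proves (a).

If $y$ is constant, then $y=1/3$ and we get a Harvey-Lawson cone. Otherwise $y$ oscillates between the first two of the roots $y_1<y_2<1<y_3$ of the cubic. These satisfy
\[
y_1+y_2+y_3=2,\qquad y_1y_2y_3=(1-y_1)(1-y_2)(y_3-1)=4a^2.
\]
The integral of a function $g(y)$ over one period is $\pi\langle g/\sqrt{y_3-y}\rangle$, where $\langle\ \rangle$ is the mean for the arcsine law on $[y_1,y_2]$. We have
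\[
\langle1/y\rangle=(y_1y_2)^{-1/2},\quad\langle1/(1-y)\rangle=((1-y_1)(1-y_2))^{-1/2},\quad\langle1-y\rangle=y_3/2.
\]
So in one period $\zeta$ turns by more than $\pi$ and $p$ turns by less than $2\pi$. The two angles have equal size, because $p\zeta$ returns to its value within a half plane. A closed orbit therefore needs at least three periods. Each contributes at least $\frac\pi4\sqrt{y_3}$, so the density exceeds $3\pi/4>2$. This proves (b).

In (c), the cone is a limit of rescaled admissible tori. Slicing their reductions by a generic sphere gives $1$-cycles close to the link, which is a finite graph. Retracting them to the graph shows that the link, with its multiplicities, is a cycle. So the two halves of each $\Pi_\alpha$ have the same multiplicity.
\qed

We now choose the metric. Let $D\subset Z_0$ be a small closed disc around $z_+$. Let $\chi_1(\zeta)$ be a cutoff function that equals $1$ near $Z_0\setminus{\rm int}\,D$, is supported in a small neighborhood of this set, and is radial on the ends. Apply the cutoff of lemma \ref{cut} along $Z$ to $\Phi_V$ and $\Phi_V+\chi_1(\Phi_{\rm flat}-\Phi_V)$, with $r^2=|\tilde p/p|(|u|^2+|v|^2)$. By proposition \ref{model} (a), the new form $\omega'$ tends to $\omega$ uniformly as $s\to0$. By (b), the change is $T^2$-invariant over the ends. So (H2) and (H3) hold for $\omega'$ when $s$ is small.

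Near $Z_0\setminus{\rm int}\,D$ the potential is now a multiple of $\Phi_{\rm flat}$. There, for small $c$, we have $J_c=J_{-c}$, and $J_c$ is invariant under the Euclidean motions
\begin{equation}\label{motion}
(\tilde p,\zeta)\mapsto(e^{i\theta}\tilde p,\ e^{-i\theta}\zeta+b)
\end{equation}
close to the identity.

\begin{lm}\label{disc}
If $D$ is small and then $s$ is small, every limit fibre for $\omega'$ has density less than $2$ at each point of $D$.
\end{lm}
\pf Otherwise there are forms $\omega_j'\to\omega$ and limit fibres $L_j$ that have density at least $2$ at points $z_j\to z_+$. A subsequence converges to a special Lagrangian cycle $L\ni z_+$ for $\omega$. By a diagonal argument $L$ is also a limit of smooth invariant tori.

We claim that $L=L_*$. Suppose not, and let $\Sigma$ and $\Sigma_*$ be the images in $Y$. Their intersections outside $H$ are isolated. Choose small discs in $\Sigma_*$ around $z_\pm$ whose boundaries miss $\Sigma$. Translate the discs by small vectors $b_\pm$ in the coordinate $\zeta'$, and join them to the rest of $\Sigma_*$ away from $\Sigma$. The translated discs are $J_0$-holomorphic. They share no open piece with $\Sigma$, since their boundaries miss it. The set $\Sigma\cap H$ has no interior in $H$, as $L$ is a smooth Lagrangian outside a set of dimension one. So for a dense set of $b_\pm$ the new cycle meets $\Sigma$ only outside $H$, with positive indices. The total intersection number is zero, so it does not meet $\Sigma$ at all. But a point of $\Sigma\setminus H$ close to $z_+$ lies on some translate, and this intersection persists for all nearby $b_+$. This proves the claim.

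So for a small fixed $r_0$ and large $j$, the density ratio of $L_j$ in the ball $B(z_j,r_0)$ is less than $1.9$. Let $r_j$ be the largest radius below $r_0$ at which it equals $1.9$. Then $r_j\to0$, as $L_j\to L_*$. Rescaling by $r_j^{-1}$ gives in the limit an invariant special Lagrangian cycle in flat $\C^3$, with $|u|=|v|$. Its density ratio is $1.9$ at radius $1$ and at most $1.9$ beyond. By monotonicity its tangent cone at infinity has density $1.9$. This contradicts lemma \ref{cone} (b).
\qed

We fix such an $\omega'$.

\begin{lm}\label{disjoint}
Distinct limit fibres are disjoint.
\end{lm}
\pf Let $L\ne L'$ be limit fibres, with images $\Sigma,\Sigma'$. By lemma \ref{line} these are limits of reduced tori $\Sigma_j,\Sigma_j'$ at levels $c_j,c_j'$ with $|c_j|=|c_j'|$. By (H2), (H3) and lemma \ref{smooth}, the only points of $H$ at which $\Sigma$ and $\Sigma'$ can meet lie in $Z_0$. We divide $\Sigma\cap\Sigma'$ into three parts and compute their contributions to $\Sigma_j\cdot\Sigma_j'=0$.

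{\it Points outside $H$.} These are isolated, and each contributes a positive number.

{\it Points $z\in D$.} By lemmas \ref{cone} and \ref{disc}, all tangent cones of $L$ and $L'$ at $z$ are Harvey-Lawson cones of multiplicity one. Take coordinates $(p,\zeta)$ centered at $z$, normalized as in lemma \ref{cone}, in which $\Omega_Y$ is a positive multiple of $dp\wedge d\zeta$. By Allard's theorem the two curves are graphs $\zeta=g(p)$ and $\zeta=g'(p)$. Each is asymptotic, with its first derivatives, to $\pm i\bar p/|p|^{1/2}$.

If the signs differ, then $g-g'$ has an isolated zero of winding number $-1$, and the two graphs have opposite orientations over the $p$-plane. The contribution is $1$.

Suppose that the signs agree. Let $G_{\zeta\bar\zeta}$, $G_{\zeta\bar p}$, $G_{p\bar p}$ be the coefficients of the reduced metric. Its potential is a smooth function of $(p,\zeta,|p|)$. So $G_{\zeta\bar\zeta}$, $G_{\zeta\bar p}$ and $|p|G_{p\bar p}$ are bounded and Lipschitz in $\zeta$, and the first and last are bounded below. The equations for a graph are
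\[
g_{\bar p}=\pm i\Big(|g_p|^2+\frac{G_{p\bar p}+2\re(G_{\zeta\bar p}\,g_p)}{G_{\zeta\bar\zeta}}\Big)^{1/2}.
\]
On the cone, $|g_p|=\frac14|p|^{-1/2}$ and $|g_{\bar p}|=\frac34|p|^{-1/2}$. Subtracting the equations for $g$ and $g'$, we find for $k=g-g'$ near $0$ that
\[
|k_{\bar p}|\le\tfrac12|k_p|+C|p|^{-1/2}|k|.
\]
Here $k\in W^{1,3}$ and $|p|^{-1/2}\in L^3$. By the similarity principle (\cite[chapter 8]{AIM}), $k$ is the product of a continuous nowhere vanishing function and a quasiregular map. Since $k(0)=0$ and $k\not\equiv0$, the zero is isolated and has positive index. The contribution is again positive.

{\it The remaining set $K_0$.} It is a compact subset of $H$, and lies where the metric is flat. Choose a compact neighborhood $O$ of it in the flat region, away from $D$, whose boundary misses $\Sigma\cap\Sigma'$. This is possible because the rest of the intersection is countable. In $O$ the curves $\Sigma_j$ and $\Sigma_j'$ are holomorphic for the same structure. They have no common component there, since they are disjoint on $\partial O$ and $\re\Omega_Y$ is exact in $O$. So $O$ contributes a nonnegative number.

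The total is zero. Hence there are no intersections outside $O$, and $O$ contributes zero. For all motions $m$ of the form (\ref{motion}) in a fixed neighborhood of the identity, $\Sigma_j$ and $m\Sigma_j'$ are still disjoint on $\partial O$. Homotopy invariance and positivity give
\begin{equation}\label{empty}
\Sigma_j\cap m\Sigma_j'\cap O=\emptyset
\end{equation}
for all these $m$ and all large $j$.

Suppose that $z\in K_0$. Take tangent cones of $L$ and $L'$ at $z$ along a common sequence of scales. They are also the limits of rescaled copies of a subsequence of $\Sigma_j$ and $\Sigma_j'$.

First assume that one cone has a piece on which $p$ covers $\C^*$. Choose a point of the other cone with $p\ne0$, and a point of this piece with the same $p$. Near the latter, the projection of the approximating curve to the $p$-plane has nonzero degree. So $\Sigma_j$ and $\Sigma_j'$ contain points that tend to $z$ and have equal $\tilde p$. A small translation moves one to the other, contrary to (\ref{empty}).

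Otherwise both cones are sums of planes $\Pi_\alpha$, by lemma \ref{cone} (c). Let $m$ be a small rotation about $z$ after which they have no plane in common. Distinct planes $\Pi_\alpha$ meet only at the origin, with index $+1$. So $\Sigma_j$ and $m\Sigma_j'$ have positive intersection number in the rescaled unit ball, again contrary to (\ref{empty}). Hence $K_0$ is empty, we may take $O$ empty, and $\Sigma\cap\Sigma'=\emptyset$.
\qed

\noindent{\bf Proof of proposition \ref{neg}:} The admissible tori and the limit fibres that meet $K$ form a compact family. They cover $K$ and are disjoint, so the fibre through a point depends continuously on the point. The other statements were proved above.
\qed

\se{The global fibration}
We now prove theorem \ref{main}. Choose constants $\eta\gg\eta_1\gg\eta_2\gg\eta_3\gg\eta_4>0$, each small in terms of the previous ones, and then take $t$ small. We require that the $3\eta$-balls around the vertices of $\Gamma$ are disjoint, and that lemmas \ref{metric} and \ref{chart} hold over them. On each edge we mark the two points at distance $2\eta$ from its vertices. The {\bf tube} of an edge is the region over the $\eta_4$-neighborhood of the part of the edge at distance at least $\eta_3$ from its vertices.

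\medskip\noindent{\it Step 1. The marked points.} At a marked point let $\Phi$ be the potential of lemma \ref{metric} (b), restricted to $E$. Use the notation of section 4, with $\delta=\delta_0/10$. Choose a constant $b$ with $\Phi<b-1$ on $D_4$. On $\{\Phi\le b+3\}$ we have $d\le C\sqrt R$, so $\kappa_0\Phi_0\le1$ there for some $\kappa_0=e^{-C\sqrt R}$. On this set replace $\Phi$ by $\widetilde{\max}(\Phi,\kappa_0\Phi_0+b)$.

The change is a compactly supported $T^2$-invariant function of $(u,v,w_2)$. We regard it as a function near $X_t$ in $P$, and add its $dd^c$ to $\omega^0$. Let $\omega^1$ be the result for all marked points. It is \k on $X_t$ and on the models, with all bounds of the form $e^{C\sqrt R}$. On each model it is invariant under the torus of that model. On $D_4\subset E$ it equals $\kappa_0dd^c\Phi_0$.

The explicit fibres of $\omega^1$ on $E$ that meet a tube are compact and small. Indeed, in the outer part of the tube they are close to flat tori, which confines the others transversally. Along a fibre, $|w_1|$ and the moment map $\mu_2$ of the rotation of $w_2$ are constant. By the last sentence of lemma \ref{metric} (b), $\log|w_2|$ then varies by $O(\eta_4R)$. The changes above do not affect this, since their supports have diameter $o(R)$.

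\medskip\noindent{\it Step 2. Exact symmetry.} Take the charts $\iota$ of lemma \ref{chart} for the $3\eta$-balls and for a slight enlargement of each tube. If $\Phi^1$ is an invariant potential of $\omega^1$, then $\varphi_\iota=\Phi^1\circ\iota-\Phi^1$ is negligible on $X_t$, and
\[
\omega^1+dd^c\varphi_\iota=\iota^*\omega^1 .
\]
This form and $\Omega_t$ are exactly invariant under the torus of the model.

At a negative vertex we identify $X_t$ with $V$ by $\iota$, and make two more changes. The coordinates $(e^{h_k},\zeta_k)$ give a $T^2$-equivariant embedding $\iota_k$ of the part of $V$ over the $k$-th end into the model $E$ of the adjacent edge. It preserves $\hat\Omega$. After multiplying $\zeta_k$ by a unit that depends only on $e^{h_k}$, it multiplies each monomial coordinate by $1+O(\zeta_k)$. So where $|\zeta_k|\le e^{-\eta_3R}$ it is negligibly close to the inclusion. With a cutoff function of $w$, we pass from $\varphi_\iota$ to $\varphi_{\iota_k}$ on
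\[
\{|\re h_k|<\delta_0/2,\ |\zeta_k|<e^{-\eta_3R}\}.
\]
The resulting potential $\Phi$ is invariant under the circle, and under $T^2$ over these three sets. We normalize it as in lemma \ref{metric} (b), before making the changes.

Put $U=\{d<\eta_1R\}$ and $K=\{d\le\eta_2R\}$. By lemma \ref{metric} (b) there is a $b$, of size $\eta_2^2R$, such that $\{\Phi\le b+3\}\subset\{d<\eta_2R/2\}$ and $\Phi<b-2$ for $d\le C\eta_3R$. By proposition \ref{model} (b) there is a smooth function $\tilde f$ on $Y$, pluriharmonic on the ends, such that $\Phi_V-\tilde f$ is $T^2$-invariant over them. Replace $\Phi$ by
\[
\widetilde{\max}(\Phi+\kappa\tilde f,\ \kappa\Phi_V+b)
\]
on $K$, and by $\Phi+\kappa\tilde f$ over the rest of the $3\eta$-ball. Here $\kappa>0$ is chosen after $t$, so small that $\kappa\tilde f$ and $\kappa\Phi_V$ are negligible. The new form is \k and circle invariant, and it equals $\kappa\,dd^c\Phi_V$ for $d\le C\eta_3R$. It is still $T^2$-invariant over the three sets above, because both arguments are invariant after subtracting $\kappa\tilde f$.

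\medskip\noindent{\it Step 3. The global metric.} At a marked point we have two charts with values in $E$, one from the vertex ($\iota$ or $\iota_k$) and one from the edge. In the first chart, the two potentials on $D_4$ are $\kappa_0\Phi_0$ and $\kappa_0G^*\Phi_0$, up to a common pluriharmonic function. The lifted map $G$ is negligibly close to the identity. Near $Q$ we join the two potentials by proposition \ref{join}. In the rest of the tube we join them by cutoff functions, within the slab $|\mu_2|\le\kappa_0$. Here $\mu_2$ is normalized to equal $2\kappa_0x$ on $D_4$. We keep the potential of each vertex over its $\eta$-ball and along its tubes up to the marked points, and that of each edge on its tube between them. Farther from $\Gamma$ we cut all the changes off to zero.

This defines a \k form $\omega_t$ on $X_t$ in the class $[\omega_P]|_{X_t}$. Outside the sets $\{d<\eta_2R/2\}$ at the negative vertices, it is negligibly close to $\omega^1$.

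\medskip\noindent{\it Step 4. The fibres.} Over the complement of the $(\eta_4/2)$-neighborhood of $\Gamma$, and away from the sets just mentioned, apply lemma \ref{ift} to the flat tori. By section 2, we may take $\Lambda=R^C$ with error $e^{-c\sqrt R}$ if $|I|=1$, and $\Lambda=e^{C\sqrt R}$ with negligible error if $|A|=1$. The exactness assumption holds by the normalization of $\Omega_t$.

In a tube, use proposition \ref{join} in the boxes $Q$. Outside the slabs use the explicit fibres with $|\re h|<\delta$, along which $\omega_t$ is $T^2$-invariant. Every other point of the tube lies on an explicit fibre of the model $E$ that stays at distance at least $e^{-C\sqrt R}$ from the degenerate orbits. Such a fibre is found by solving the moment map equations over the circle of $\im h$, so it satisfies lemma \ref{ift} with $\Lambda=e^{C\sqrt R}$. The error is negligible, and the lemma gives the fibre through the point.

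Wherever two of these constructions apply, both give smooth tori close to the same reference torus. They agree by the uniqueness in lemma \ref{ift}; where $|I|=1$ we use the uniqueness with $\Lambda=R^C$.

Over the $\eta$-ball of a positive vertex the metric is $T^2$-invariant. So the fibres already constructed there are explicit. They enclose the remaining level sets, which are therefore compact and complete the fibration.

At a negative vertex we check the assumptions of section 6. (H1) holds by step 2. The fibres already constructed near $\partial K$ lie in $U$, so they are invariant, and they give (H2). Over $\{|\re h_k|<\delta_0/2\}$ the form $\omega_t$ is $T^2$-invariant near the whole level $\mu=0$ of the end. On this level $\mu_2$ is strictly monotone in $|\zeta_k|$ for fixed $h_k$. So the level sets through the points of $Z$ are trapped between the compact fibre of proposition \ref{model} (b) and a compact fibre of the tube beyond $K$. This gives (H3). Proposition \ref{neg} now completes the fibration, after a last change of $\omega_t$ near $Z_0$ which does not affect the fibres outside $K$.

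\medskip\noindent{\it Step 5. The base.} Let $B_t$ be the set of fibres with the flat topology, and let $F_t:X_t\to B_t$ be the projection. It is continuous, so $B_t$ is compact and connected. Each fibre has a regular point of multiplicity one. By Allard's theorem each nearby fibre meets a small transversal $3$-disc at this point exactly once. So $B_t$ is a closed topological $3$-manifold.

The fibres are connected, so $\pi_1(X_t)\to\pi_1(B_t)$ is onto. We show that $\pi_1(X_t)$ is generated by the fundamental group of a fibre. Since $\lambda$ gives triangulations, the equation of $X_t$ is nondegenerate for small $t$. By Oka's theorem (\cite[theorem 1.1]{BK}), the part of $X_t$ in the open orbit of $P$ has fundamental group $N$, and this group maps onto $\pi_1(X_t)$. Choose a vertex $v_i$ of the dual polytope and a vertex $m$ of $\Delta$ with $\langle m,v_i\rangle=-1$. The class $v_i$ is a small loop around the divisor $z_i=0$, so it is trivial in $X_t$. A flat torus with $A=\{m\}$ has fundamental group $m^\perp$, and $N=m^\perp\oplus\Z v_i$. Hence $B_t$ is simply connected. By Perelman's theorem (\cite{MT}) it is homeomorphic to $S^3$.

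Let $\tilde\Gamma$ consist of the singular explicit fibres, the singular fibres of proposition \ref{join}, and the limit fibres at the negative vertices. The first two kinds form a copy of $\Gamma$ outside neighborhoods of the negative vertices. The limit fibres lie in $\{\mu=0\}$, which meets each transversal disc away from $Z$ in a surface. All other fibres are smooth tori whose deformations foliate a neighborhood. This proves theorem \ref{main}.
\qed

\noindent{\bf Remark:} We have not determined which of the limit fibres are singular, nor the types of their singular points outside $D$. By lemma \ref{disc}, the fibre through each point of the disc $D$ has a Harvey-Lawson cone there. This agrees with the codimension one singular locus expected by Ruan \cite{sl3} and Joyce \cite{J1}.

\end{document}
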